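\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Cut}{\operatorname{Cut}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\Seg}{\operatorname{Seg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\scal}[2]{\langle #1 , #2 \rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\begin{document}

\title{Optimal transport on compact Lie groups and symmetric spaces:\\
smoothness from the concavity of the Hessian of the squared distance}
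\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimal transport map between two smooth positive densities on a compact Riemannian manifold may be discontinuous. Its smoothness has been established on a short list of manifolds: flat manifolds, symmetric spaces of rank one, products of round spheres, and some of their perturbations and quotients. This list contains no irreducible symmetric space of higher rank, and in particular none of the groups $SU(n)$ for $n\geq 3$.

We settle the question for all compact locally symmetric spaces: optimal transport between smooth positive densities is always smooth if and only if the sectional curvature is nonnegative. On a Lie group, a partial fraction expansion shows that the Hessian of the squared distance is a concave matrix-valued function of the log, which is a strong form of the Ma--Trudinger--Wang condition. We deduce that the optimal map is a homeomorphism when the densities are bounded away from zero and infinity, and a diffeomorphism that avoids the cut locus when they are smooth and positive. The same results hold on compact Lie groups with a bi-invariant metric, on compact normal homogeneous spaces and on biquotients, including the Gromoll--Meyer exotic sphere.
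\end{abstract}

\section{Introduction and overview of the results}

On a compact Riemannian manifold, McCann \cite{mccann} showed that there is a unique map $T$ that transports one probability density onto another at the least quadratic cost. Deciding on which manifolds this map is smooth is a central problem of the theory \cite[Chap.~12]{villani}. Two difficulties have to be overcome. The first is the sign of a fourth-order derivative of the squared distance, the tensor of Ma, Trudinger and Wang (MTW) \cite{mtw}. Its nonnegativity is necessary for continuity \cite{loeper1}, but it is a non-local condition that has been checked in few cases. The second is the cut locus, where the cost is singular and from which the optimal map has to be kept away.

Symmetric spaces are the natural test case. The sphere was treated by Loeper \cite{loeper2}, the spaces of rank one by Kim and McCann \cite{km2} and by Delano\"e and Rouvi\`ere \cite{dr}, and the products of spheres by Figalli, Kim and McCann \cite{fkm2}. To the best of our knowledge, neither the sign of the MTW tensor nor the continuity of optimal maps was known on irreducible compact symmetric spaces of rank at least two. We obtain both, together with smoothness, in all ranks.

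Our approach uses the Hessian of the squared distance, which also appears in geometric statistics. To study the empirical Fr\'echet mean, Pennec \cite{pennec} moved the foot-point of the Riemannian log and parallel transported the result back to a fixed tangent space. This \emph{neighboring log} is a map between vector spaces. Its expansion, derived from Gavrilov's double exponential \cite{gavrilov}, involves only the curvature and its covariant derivatives. In \cite{pennec}, the first terms describe the effect of the Hessian of the squared distance on the variance of the mean. Here we keep all the terms, and we study this Hessian as a function of the log.

\paragraph{Assumptions and objectives}
The cost is $c=\frac12\dist^2$. We first work on a compact quotient $X=G/\Gamma$ of a Lie group $G$ with a bi-invariant metric by a discrete group of isometries. We then allow further quotients by free isometric actions of compact groups, and we say that the resulting manifolds are of \emph{bi-invariant type}. Our goal is the regularity of $T$ on these manifolds, with no smallness assumption on the densities.

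\paragraph{The neighboring log on a Lie group}
In Section \ref{sec:log}, we differentiate the neighboring log with respect to its foot-point. With the Hermitian operator $\theta(w)=i\ad_w$, the Hessian of $c(\cdot,\exp_x w)$ at $x$ is
\[
\Theta(w)=\Id+\sum_{k\geq1}\Big(2\,\Id-2\pi k\,\big(2\pi k-\theta(w)\big)^{-1}-2\pi k\,\big(2\pi k+\theta(w)\big)^{-1}\Big).
\]
Since $\theta$ is linear in $w$ and matrix inversion is convex, $\Theta$ is concave (Theorem \ref{thm:concave}). As a consequence, differences of squared distances are convex in normal coordinates, up to and across the cut locus (Theorem \ref{thm:convex}).

\paragraph{Continuity of the optimal map}
In Section \ref{sec:cont}, we combine this convexity with a volume inequality for homotheties in normal coordinates. We obtain a Harnack-type estimate that does not require the cost to be smooth (Theorem \ref{thm:harnack}). It implies that $T$ is a homeomorphism when the densities are bounded away from zero and infinity, and that the transport stays uniformly away from the conjugate locus of $G$ (Theorem \ref{thm:cont}).

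\paragraph{Smoothness of the optimal map}
In Section \ref{sec:smooth}, we differentiate the Monge--Amp\`ere equation along right-invariant vector fields. The squared norm of the gradient turns out to be a global barrier, which gives a bound on the second derivatives of the potential (Theorem \ref{thm:C2}). The method of continuity then gives smoothness.

\paragraph{Quotients and locally symmetric spaces}
Section \ref{sec:quot} contains the two main results. On every manifold of bi-invariant type, the optimal map between smooth positive densities is a smooth diffeomorphism (Theorem \ref{thm:main}). A compact locally symmetric space has this property if and only if its sectional curvature is nonnegative (Theorem \ref{thm:locsym}).

\section{Optimal transport on Riemannian manifolds}

\subsection{Riemannian manifolds}

All manifolds are connected and complete, and $n$ denotes the dimension. The minimizing vectors at $x$ form the closed set
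\[
\Seg(x)=\{v\in T_x\M : |v|=\dist(x,\exp_x v)\},
\]
whose interior is the injectivity domain $\Inj(x)$. The cut locus $\Cut(x)=\exp_x(\partial\Seg(x))$ is closed and has measure zero. The map $\exp_x$ is a diffeomorphism from $\Inj(x)$ onto $\M\setminus\Cut(x)$, with inverse $\log_x$.

The function $c(\cdot,y)$ is locally semiconcave. Outside $\Cut(y)$ it is smooth, with gradient $-\log_x y$ at $x$. Along a smooth curve $y_s$, the first variation formula gives the right derivative
\begin{equation}\label{eq:firstvar}
\frac{d}{ds^+}\,c(x,y_s)=-\max\big\{\scal{p}{\dot y_s} : p\in\Seg(y_s),\ \exp_{y_s}p=x\big\}.
\end{equation}
Suppose that $u+c(\cdot,y)$ has a minimum at $x$. We use the two following facts.
\begin{itemize}
\item[(F1)] If $u$ is differentiable at $x$, then $\nabla u(x)\in\Seg(x)$ and $y=\exp_x\nabla u(x)$. This follows from Eq.~\eqref{eq:firstvar}.
\item[(F2)] If $u$ is $C^2$, then $y\notin\Cut(x)$. Indeed, the second difference quotients of $c(\cdot,y)$ are unbounded below at a cut point \cite[Prop.~2.5]{cms}.
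\end{itemize}

\begin{definition}[Convexity at a base point]
When $\Seg(y)$ is convex, a function $\varphi$ on $\M$ is called $y$-convex if $\varphi\circ\exp_y$ is convex on $\Seg(y)$.
\end{definition}
The sublevel sets of a $y$-convex function are continuous images of convex sets, so they are connected.

\subsection{Potentials and optimal maps}

Two bounded functions $u,u^*$ are \emph{conjugate} if
\[
u(x)=\max_y\,\big(-c(x,y)-u^*(y)\big)\qquad\text{and}\qquad u^*(y)=\max_x\,\big(-c(x,y)-u(x)\big).
\]
Their \emph{gap} $D(x,y)=u(x)+u^*(y)+c(x,y)$ is nonnegative, and each of the functions $D(x,\cdot)$ and $D(\cdot,y)$ has a zero. On a compact manifold, $u$ and $u^*$ are Lipschitz with constant $\diam\M$.

\begin{theorem}[Existence and uniqueness of the optimal map \cite{mccann}]
Let $f,g$ be positive probability densities on a compact manifold. There is a conjugate pair $(u,u^*)$ such that some coupling of $f$ and $g$ is concentrated on $\{D=0\}$. This property determines $u$ up to a constant. The coupling is the unique optimal one, and it is induced by the map $T(x)=\exp_x\nabla u(x)$.
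\end{theorem}
We call $u$ the \emph{potential} of $(f,g)$.

\subsection{Regularity of optimal maps}

The Euclidean theory is due to Caffarelli \cite{caf1,caf2}, and Cordero-Erausquin \cite{cordero} extended it to flat tori. For general costs, Ma, Trudinger and Wang \cite{mtw,tw} obtained second derivative estimates from a sign condition on the \emph{cross-curvature}
\begin{equation}\label{eq:cross}
\mathfrak S_w(\xi,\eta)=-\frac{\partial^4}{\partial s^2\partial t^2}\Big|_{s=t=0}c\big(\exp_x(t\xi),\exp_x(w+s\eta)\big),\qquad w\in\Inj(x).
\end{equation}
The weak MTW condition asks that $\mathfrak S_w(\xi,\eta)\geq0$ when $\xi\perp\eta$. Kim and McCann \cite{km1,km2} studied the stronger requirement that this holds for all $\xi,\eta$. They verified it on the sphere and showed that it passes to products and to Riemannian submersions.

Loeper \cite{loeper1} proved that the weak MTW condition is necessary for continuity. In particular, a compact manifold with a plane of negative curvature carries smooth positive densities whose optimal map is discontinuous. Positive curvature is not sufficient \cite{kim}. Further necessary conditions and sufficient conditions are given in \cite{lv,frv1}, and perturbations of spheres and of their quotients are treated in \cite{dg,lv,frv2}. On an arbitrary compact manifold, the optimal map between smooth positive densities is smooth outside a closed set of measure zero \cite{df}. The work closest to ours is \cite{fkm2}. It proves smoothness on products of spheres, by keeping the map away from the cut locus and then applying the local theory of \cite{fkm1}.

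\subsection{Manifolds of bi-invariant type}

From now on, $G=\R^m\times G_0$, where $G_0$ is a compact simply connected Lie group, and $G$ carries a bi-invariant metric. Either factor may be trivial. We denote by $X=G/\Gamma$ a compact manifold, where $\Gamma$ is a discrete group of isometries acting freely on $G$. Every compact connected Lie group with a bi-invariant metric is of this form.

\begin{definition}[Bi-invariant type]
A compact manifold is of bi-invariant type if it is obtained from such an $X$ by finitely many successive quotients by free isometric actions of compact (possibly finite) Lie groups.
\end{definition}
This class contains the compact normal homogeneous spaces, hence all compact symmetric spaces. It also contains the biquotients of compact groups with the metric induced by a bi-invariant metric, such as the exotic $7$-sphere of Gromoll and Meyer \cite{gm}.

\section{The neighboring log on a Lie group}\label{sec:log}

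We identify all the tangent spaces of $G$ with the Lie algebra $\g$ by left translation. Then $\exp_x v=xe^v$, and $\Seg(x)=\Seg$ and $\Inj(x)=\Inj$ do not depend on $x$. For $w\in\g$, the operator $\theta(w)=i\ad_w$ is Hermitian on $\g\otimes\mathbb C$. The differential of $\exp_x$ at $w$ is $(1-e^{-\ad_w})/\ad_w$. The first conjugate point along $e^{tw}$ is thus at $t=2\pi/\|\theta(w)\|$, so that
\begin{equation}\label{eq:norm}
\|\theta(w)\|\leq2\pi\ \text{ on }\Seg,\qquad \|\theta(w)\|<2\pi\ \text{ on }\Inj.
\end{equation}

\subsection{The injectivity domain}

The cut locus of a compact group is classically described through a maximal torus \cite{sakai}. We need the following form of this description. Let $\mathcal L=\{\omega\in\g:e^\omega=1\}$. This set is closed and $\Ad$-invariant, and $0$ is isolated in it. We claim that
\begin{equation}\label{eq:seg}
\Seg=\big\{p\in\g : \scal{p}{\omega}\leq\tfrac12|\omega|^2\ \text{ for all }\omega\in\mathcal L\big\}.
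\end{equation}

Let $p\in\Seg$ and $\omega\in\mathcal L$. A maximizer $\omega'$ of $\scal{p}{\cdot}$ on the compact adjoint orbit of $\omega$ commutes with $p$. Hence $e^{p-\omega'}=e^p$ and $|p-\omega'|\geq|p|$, which gives $\scal p\omega\leq\scal p{\omega'}\leq\frac12|\omega|^2$.

Conversely, let $p$ satisfy the inequalities. Choose a maximal abelian subalgebra $\mathfrak t$ containing $p$, and a vector $p'\in\Seg$ with $e^{p'}=e^p$. The vector $p'$ is conjugate to an element of $\mathfrak t$, and two conjugate elements of $\exp\mathfrak t$ are conjugate under the Weyl group. Thus there is $p''\in\mathfrak t$ with $|p''|=|p'|$ and $e^{p''}=e^p$. The inequality for $\omega=p-p''\in\mathcal L$ reads $|p|\leq|p''|$, so $p\in\Seg$.

Near a given $p$, only a compact subset of $\mathcal L\setminus\{0\}$ matters in Eq.~\eqref{eq:seg}. If $p\in\partial\Seg$, equality therefore holds for some $\omega\neq0$. This $\omega$ maximizes $\scal p\cdot$ on its orbit, so it commutes with $p$, and $p-\omega$ is a second minimizing vector for $e^p$.

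\begin{theorem}[The injectivity domain of $G$]\label{thm:seg}
The sets $\Seg$ and $\Inj$ are convex. Every cut point of $x$ is joined to $x$ by at least two minimizing geodesics.
\end{theorem}

\subsection{Concavity of the Hessian of the squared distance}

Let $\Pi$ denote parallel transport along geodesics. The neighboring log of \cite{pennec} is $l_x(v,w)=\Pi_{\exp_xv}^x\log_{\exp_xv}(\exp_xw)$. On a general manifold, its expansion begins with $w-v+\frac16R(w,v)(v-2w)$. On $G$, the transport from $xe^v$ back to $x$ is $\Ad(e^{v/2})$, so the whole series sums to
\[
l_x(v,w)=\log\big(e^{-v/2}\,e^{w}\,e^{-v/2}\big)\qquad (w\in\Inj,\ v\text{ small}).
\]
Since the gradient of $c(\cdot,y)$ is minus the log, the Hessian of $c(\cdot,xe^w)$ at $x$ is $\Theta(w)=-\partial_vl_x(0,w)$. The left-trivialized derivative of $e^{-v/2}e^we^{-v/2}$ at $v=0$ is $-\frac12(1+e^{-\ad_w})$. Composing it with the inverse of the differential of the exponential, we find
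\begin{equation}\label{eq:theta}
\Theta(w)=\frac{\ad_w}2\coth\frac{\ad_w}2=\frac{\theta(w)}2\cot\frac{\theta(w)}2\ \leq\ \Id.
\end{equation}

We now use partial fractions, as is usual in the theory of operator convex functions \cite[Chap.~V]{bhatia}. For $|t|<2\pi$,
\[
\frac t2\cot\frac t2=1+\sum_{k\geq1}\Big(2-\frac{2\pi k}{2\pi k-t}-\frac{2\pi k}{2\pi k+t}\Big).
\]
By Eq.~\eqref{eq:norm}, the resolvents $R_{k,\pm}=(2\pi k\pm\theta(w))^{-1}$ are positive definite for $w\in\Inj$. Because $\theta$ is linear, the second derivative of $R=R_{k,\pm}$ in the direction $\eta$ is $2R\,\theta(\eta)R\,\theta(\eta)R$. We may differentiate term by term, since the series converges locally uniformly for complex $w$ near $\Inj$. This gives the following formula.

\begin{theorem}[Concavity of the Hessian]\label{thm:concave}
For $w\in\Inj$ and $\xi,\eta\in\g$, the cross-curvature of $G$ is
\begin{equation}\label{eq:sos}
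\mathfrak S_w(\xi,\eta)=-\frac{d^2}{ds^2}\Big|_{s=0}\scal{\Theta(w+s\eta)\xi}{\xi}
=\sum_{k\geq1}\sum_{\pm}4\pi k\,\big|R_{k,\pm}^{1/2}\,\theta(\eta)\,R_{k,\pm}\,\xi\big|^2\ \geq\ 0.
\end{equation}
In particular, $\Theta$ is concave on $\Inj$ for the order of symmetric matrices.
\end{theorem}
At $w=0$, the sum equals $\frac16|[\xi,\eta]|^2=\frac23\scal{R(\xi,\eta)\eta}{\xi}$, in agreement with the cubic term of the neighboring log.

\subsection{Convexity of differences of squared distances}

We integrate this inequality by the argument of \cite{loeper1,km1}. Fix $y,z\in G$, and consider on $\Seg$ the function
\[
F(p)=c(\exp_yp,y)-c(\exp_yp,z)=\tfrac12|p|^2-c(\exp_yp,z).
\]
It is continuous and locally semiconvex. For almost every $p\in\Inj$, the point $x=\exp_yp$ lies outside $\Cut(y)\cup\Cut(z)$, and $F$ is smooth near $p$. Fix such a $p$ and a direction $\eta$. Let $\xi$ and $\alpha$ be the velocity and the covariant acceleration of the curve $x(s)=\exp_y(p+s\eta)$ at $s=0$. For $w\in\Inj$, we set
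\[
\Phi(w)=\frac{d^2}{ds^2}\Big|_{s=0}c\big(x(s),\exp_xw\big)=\scal{\Theta(w)\xi}{\xi}-\scal w\alpha .
\]
This is a concave function on a convex open set. The gradient of $c(x(s),\cdot)$ at $y$ is $-(p+s\eta)$, which is affine in $s$. Thus $\log_xy$ is a critical point of $\Phi$, hence a maximum, and
\[
D^2F(p)(\eta,\eta)=\Phi(\log_xy)-\Phi(\log_xz)\geq0.
\]
The singular part of the distributional Hessian of a semiconvex function is nonnegative. So $F$ is convex on $\Inj$, and on $\Seg$ by continuity.

\begin{theorem}[Global convexity]\label{thm:convex}
For all $y,z\in G$, the function $c(\cdot,y)-c(\cdot,z)$ is $y$-convex.
\end{theorem}

\subsection{Volume of homothetic sets}

The Jacobian of $\exp_y$ vanishes on the conjugate locus, but we can control it under homotheties. Writing $\theta=\theta(p)$, it is
\[
j(p)=\det\frac{\sin(\theta/2)}{\theta/2}=\det\Big(1-\frac\theta{2\pi}\Big)\det\Big(1+\frac\theta{2\pi}\Big)\,j_1(p),\qquad
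j_1(p)=\prod_{k\geq2}\det\Big(1-\frac{\theta^2}{4\pi^2k^2}\Big).
\]
Let $p,q\in\Seg$, $0<t\leq1$ and $p_t=(1-t)q+tp$. By Eq.~\eqref{eq:norm},
\[
1\pm\frac{\theta(p_t)}{2\pi}\ \geq\ t\Big(1\pm\frac{\theta(p)}{2\pi}\Big)\ \geq\ 0 .
\]
Each of the first two determinants thus loses at most a factor $t^n$ from $p$ to $p_t$. The function $\log j_1$ is concave on $\Seg$, as a sum of log-determinants of affine functions. Moreover $2^{-n}\leq j_1\leq1$, because $\prod_{k\geq2}(1-k^{-2})=\frac12$. Therefore
\[
j_1(p_t)\geq j_1(q)^{1-t}j_1(p)^t\geq2^{-n(1-t)}j_1(p)\geq t^nj_1(p).
\]
Altogether $j(p_t)\geq t^{3n}j(p)$, and the homothety $p\mapsto p_t$ contributes one more factor $t^n$ to volumes.

\begin{theorem}[Volume of homothetic sets]\label{thm:vol}
Let $B\subset G$ be closed, $y\in G$, $q\in\Seg$ and $0<t\leq1$. The set
\[
H^t_{y,q}(B)=\big\{\exp_y((1-t)q+tp) : p\in\Seg,\ \exp_yp\in B\big\}
\]
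has volume at least $t^N\vol B$, where $N=4n$.
\end{theorem}
We will use this together with the following observation. If $\varphi$ is $y$-convex and $\varphi\leq b$ on $B$, then $\varphi\leq(1-t)\varphi(\exp_yq)+tb$ on $H^t_{y,q}(B)$.

\section{Continuity of the optimal map}\label{sec:cont}

In this section, $f$ and $g$ are probability densities on $X=G/\Gamma$ with $\Lambda^{-1}\leq f,g\leq\Lambda$. We follow the plan of Caffarelli's localization argument \cite{caf1}, which was adapted to MTW costs in \cite{fkm1}. As in the work on boundaries and degenerate densities \cite{caf2,js}, a doubling property takes the place of the comparison with the Lebesgue measure. We never linearize the cost over a section, so the cut locus needs no separate treatment.

\subsection{Lifting the problem to the group}

We lift $f,g,u,u^*$ to $\Gamma$-invariant functions on $G$, with the same names. The cost on $X$ is the minimum of the cost on $G$ over a $\Gamma$-orbit. Hence $u$ and $u^*$ are conjugate on $G$, and the gap on $X$ is the minimum over an orbit of the gap $D$ on $G$. In particular, $D(x,y)=0$ implies $\dist(x,y)\leq\diam X$. The sublevel sets of $D(\cdot,y)$ are compact, since $u$ is bounded.

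The map $T=\exp\nabla u$ is defined almost everywhere on $G$, commutes with $\Gamma$ and lifts the optimal map. Summing a compactly supported test function over $\Gamma$ shows that $T$ pushes $f\vol$ to $g\vol$ on $G$. For a compact set $B\subset G$, let
\[
\TT(B)=\{y: D(x,y)=0\text{ for some }x\in B\}.
\]
By (F1), the zero of $D(x,\cdot)$ is unique for almost every $x$, and the zero of $D(\cdot,y)$ is unique for almost every $y$. So $T^{-1}(\TT(B))=B$ up to a null set, and
\begin{equation}\label{eq:mass}
\Lambda^{-2}\vol B\leq\vol\TT(B)\leq\Lambda^2\vol B.
\end{equation}
Finally, $D(\cdot,y)=u^*(y)+\max_z\big(c(\cdot,y)-c(\cdot,z)-u^*(z)\big)$ is $y$-convex by Theorem \ref{thm:convex}.

\subsection{A Harnack-type estimate on sections}

Fix $y\in G$ and $h>0$. The \emph{section} $Q=\{x:D(x,y)\leq2h\}$ is compact and has nonempty interior. Fix a point $x_1$ with $D(x_1,y)\leq h$. For $z\in G$, we set $\psi_z=c(\cdot,y)-c(\cdot,z)$, so that
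\begin{equation}\label{eq:gap}
D(x,z)-D(x',z)=D(x,y)-D(x',y)-\psi_z(x)+\psi_z(x').
\end{equation}
Our goal is to turn an upper bound for $\psi_z-\psi_z(x_1)$ on $Q$ into a lower bound.

We use Theorem \ref{thm:convex} in both variables. The function $\psi_z$ is $y$-convex. For fixed $x$, the function $z\mapsto\psi_z(x)-\psi_z(x_1)$ equals $c(x_1,z)-c(x,z)$ up to a constant, so it is $x_1$-convex, and it vanishes at $z=y$. With $a=4n+4$, we define the closed sets
\[
Z_b=\big\{z:\max_Q\psi_z-\psi_z(x_1)\leq b\big\},\qquad
Y=\big\{z:\max_Q\psi_z-\min_Q\psi_z\leq ah\big\}\subset Z_{ah}.
\]

\paragraph{The set $Y$ is not small}
The minimizing vectors from $y$ to the points of $Q$ form a convex body $\widehat Q$. Let $p_0$ be its centroid, and let $B=H^{1/2}_{y,p_0}(Q)\subset Q$. If $z\in\TT(B)$, then $D(x,z)=0$ for some $x=\exp_yp$ with $p\in\frac12(p_0+\widehat Q)$. Eq.~\eqref{eq:gap} then gives $\psi_z\leq\psi_z(x)+2h$ on $Q$.

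Let $q\in\widehat Q$. By the classical property of the centroid, $p_0-\frac1n(q-p_0)\in\widehat Q$. Hence $p=\frac1{2n+2}\,q+\frac{2n+1}{2n+2}\,q'$ for some $q'\in\widehat Q$. The convexity of $\psi_z\circ\exp_y$ yields $\psi_z(\exp_yq)\geq\psi_z(x)-2(2n+1)h$. The oscillation of $\psi_z$ on $Q$ is thus at most $ah$, which means that $\TT(B)\subset Y$. By Theorem \ref{thm:vol} and Eq.~\eqref{eq:mass},
\begin{equation}\label{eq:Y}
0<\vol Q\leq2^N\vol B\leq2^N\Lambda^2\vol Y.
\end{equation}

\paragraph{The set $Z_{ah}$ is not large}
Let $z\in Z_{h/2}$. If $D(x,y)=2h$, then Eq.~\eqref{eq:gap} gives $D(x,z)-D(x_1,z)\geq2h-h-h/2>0$. So the set $\{D(\cdot,z)\leq D(x_1,z)\}$ does not meet $\{D(\cdot,y)=2h\}$. This set is connected and contains $x_1$, hence it lies in $Q$. It also contains a zero of $D(\cdot,z)$. This proves that $Z_{h/2}\subset\TT(Q)$.

If $q$ is a minimizing vector from $x_1$ to $y$, then $H^{1/(2a)}_{x_1,q}(Z_{ah})\subset Z_{h/2}$ by $x_1$-convexity. Together with Eqs.~\eqref{eq:mass} and \eqref{eq:Y}, this gives
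\begin{equation}\label{eq:Z}
\vol Z_{ah}\leq(2a)^N\Lambda^2\vol Q\leq(4a)^N\Lambda^4\vol Y.
\end{equation}
In particular, $\vol Z_{ah}$ is positive and finite.

\paragraph{Comparison of the two sets}
Suppose that $z_0\in Z_{ah}$ and $x_2\in Q$ satisfy $\psi_{z_0}(x_2)-\psi_{z_0}(x_1)=-Mh$ with $M>2a$. The function $\chi(z)=\psi_z(x_2)-\psi_z(x_1)$ is $x_1$-convex. It is at most $ah$ on $Z_{ah}$ and at least $-ah$ on $Y$.

Let $q$ be a minimizing vector from $x_1$ to $z_0$, and let $t=1-2a/M$. The set $H^t_{x_1,q}(Z_{ah})$ is contained in $Z_{ah}$. On this set, $\chi\leq-2ah+tah<-ah$, so it is disjoint from $Y$. By Theorem \ref{thm:vol},
\[
\vol Y\leq(1-t^N)\vol Z_{ah}\leq\frac{2aN}M\vol Z_{ah}.
\]
Comparing with Eq.~\eqref{eq:Z}, we get $M\leq M_0$, where $M_0=2aN(4a)^N\Lambda^4$.

\begin{theorem}[Harnack-type estimate]\label{thm:harnack}
Let $Q=\{D(\cdot,y)\leq2h\}$ and $D(x_1,y)\leq h$. Let $z\in G$ and $\psi=c(\cdot,y)-c(\cdot,z)$. If $\psi\leq\psi(x_1)+h$ on $Q$, then $\psi\geq\psi(x_1)-M_0h$ on $Q$, where $M_0$ depends only on $n$ and $\Lambda$.
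\end{theorem}

\subsection{Contact sets are single points}

Suppose, for a contradiction, that the compact set $C=\{x:D(x,y_0)=0\}$ has at least two points. Among the minimizing vectors from $y_0$ to the points of $C$, let $p_1$ have the largest norm, and let $x_1=\exp_{y_0}p_1$. Choose $x_2\in C\setminus\{x_1\}$. For a positive multiple $e$ of $p_1$, we set
\[
\varphi(x)=\max\{\scal pe : p\in\Seg,\ \exp_{y_0}p=x\}.
\]
On $C$, this function attains its maximum at $x_1$ only. We scale $e$ so that $\varphi(x_2)=\varphi(x_1)-1$.

Let $y_s=\exp_{y_0}(se)$, and fix $0\leq\alpha<\beta$. As $\varepsilon\downarrow0$, Eq.~\eqref{eq:firstvar} gives
\begin{align}
c(x,y_{\alpha\varepsilon})-c(x,y_{\beta\varepsilon})&=(\beta-\alpha)\varphi(x)\,\varepsilon+o(\varepsilon)&&\text{for fixed }x,\label{eq:lim1}\\
c(x_\varepsilon,y_{\alpha\varepsilon})-c(x_\varepsilon,y_{\beta\varepsilon})&\leq(\beta-\alpha)\varphi(x)\,\varepsilon+o(\varepsilon)&&\text{if }x_\varepsilon\to x.\label{eq:lim2}
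\end{align}
For the second line, we integrate Eq.~\eqref{eq:firstvar} over $[\alpha\varepsilon,\beta\varepsilon]$ and use that limits of minimizing vectors are minimizing.

Let $Q_\varepsilon=\{D(\cdot,y_\varepsilon)\leq2\varepsilon\}$. These sets stay bounded as $\varepsilon\downarrow0$, and all their accumulation points lie in $C$, where $\varphi\leq\varphi(x_1)$. Therefore, by Eqs.~\eqref{eq:lim1} and \eqref{eq:lim2}, the function $\psi=c(\cdot,y_{\alpha\varepsilon})-c(\cdot,y_{\beta\varepsilon})$ satisfies
\begin{equation}\label{eq:tilt}
\max_{Q_\varepsilon}\psi-\psi(x_1)\leq o(\varepsilon),\qquad\psi(x_2)-\psi(x_1)=-(\beta-\alpha)\varepsilon+o(\varepsilon).
\end{equation}

We first take $(\alpha,\beta)=(0,1)$. Let $x_\varepsilon\in Q_\varepsilon$ be a zero of $D(\cdot,y_\varepsilon)$. Eq.~\eqref{eq:gap}, with $y=y_0$ and $z=y_\varepsilon$, gives
\begin{align*}
D(x_1,y_\varepsilon)&\leq\psi(x_\varepsilon)-\psi(x_1)\leq o(\varepsilon),\\
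D(x_2,y_\varepsilon)&=D(x_1,y_\varepsilon)+\psi(x_1)-\psi(x_2)=\varepsilon+o(\varepsilon).
\end{align*}
For small $\varepsilon$, we thus have $D(x_1,y_\varepsilon)\leq\varepsilon$ and $x_2\in Q_\varepsilon$.

We now take $(\alpha,\beta)=(1,M_0+2)$. For small $\varepsilon$, Eq.~\eqref{eq:tilt} contradicts Theorem \ref{thm:harnack} with $y=y_\varepsilon$, $z=y_{\beta\varepsilon}$ and $h=\varepsilon$. So $C$ is a single point.

The roles of $x$ and $y$ are symmetric, so $\{D=0\}$ is the graph of a bijection $T$ of $G$. This graph is closed and $\dist(x,T(x))$ is bounded, hence $T$ is a homeomorphism. It commutes with $\Gamma$, and it descends to a homeomorphism of $X$ whose graph is the zero set of the gap on $X$.

\subsection{Distance to the conjugate locus}

Suppose that $y=T(x)\in\Cut(x)$ in $G$. By Theorem \ref{thm:seg}, there are two minimizing vectors $p\neq p'$ from $y$ to $x$. Since $D(\cdot,y)$ is $y$-convex and nonnegative, it vanishes at $\exp_y\frac12(p+p')$. This point is closer to $y$ than $x$ is, so it is a second zero of $D(\cdot,y)$. This is impossible, and thus $T(x)\notin\Cut(x)$.

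A compactness argument makes this uniform. Consider a sequence of problems with the same $\Lambda$, and points $x_i$ such that $v_i=\log_{x_i}T_i(x_i)$ satisfies $\|\theta(v_i)\|\to2\pi$. The quantity $\|\theta(v)\|^2=4\|R(\cdot,v)v\|$ is invariant under isometries, so we may take the $x_i$ in a compact set. Along a subsequence, $(x_i,v_i)\to(x,v)$, the normalized conjugate pairs converge uniformly, and the optimal couplings on $X$ converge weakly.

The limit pair is conjugate. The limit coupling is concentrated on the zero set of its gap, and its marginals have densities between $\Lambda^{-1}$ and $\Lambda$. The preceding results thus apply to the limit problem. But $D(x,xe^v)=0$ with $v\in\Seg$ and $\|\theta(v)\|=2\pi$, so $xe^v\in\Cut(x)$ by Eq.~\eqref{eq:norm}. This is a contradiction.

\begin{theorem}[Continuity on $G/\Gamma$]\label{thm:cont}
Let $f,g$ be probability densities on $X=G/\Gamma$ with $\Lambda^{-1}\leq f,g\leq\Lambda$. The zero set of the gap is the graph of a homeomorphism of $X$. Its lift $T$ to $G$ satisfies $T(x)\notin\Cut(x)$ for all $x$. Moreover, there is $\delta=\delta(X,\Lambda)>0$ such that $v=\log_xT(x)$ satisfies
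\[
|v|\leq\diam X\qquad\text{and}\qquad\|\theta(v)\|\leq2\pi-\delta.
\]
\end{theorem}

\section{Smoothness of the optimal map}\label{sec:smooth}

\subsection{The Monge--Amp\`ere equation}

Let $f,g$ be smooth and positive on $X$. We call a function $u\in C^2(X)$ \emph{admissible} if its lift to $G$ satisfies, at every point,
\[
v=\nabla u\in\Inj\qquad\text{and}\qquad W=\nabla^2u+\Theta(v)>0.
\]
Let $T=\exp\nabla u$. Differentiating the identity $\nabla u(x)+\nabla_xc(x,T(x))=0$ gives $dT=(d\exp_x)_v\circ W$. So $T$ is a local diffeomorphism of $X$. It is homotopic to the identity, hence it is a diffeomorphism, and so is its lift to $G$. It pushes $f$ to $g$ exactly when
\begin{equation}\label{eq:MA}
\log\det W=\Psi(x,v),\qquad\Psi(x,v)=\log f(x)-\log g(xe^v)-\log j(v).
\end{equation}

An admissible solution of Eq.~\eqref{eq:MA} is the potential of $(f,g)$. Indeed, for each $y\in G$ the function $u+c(\cdot,y)$ attains its minimum, and by (F1) it can do so only at $T^{-1}(y)$. If $-u^*(y)$ denotes this minimum, then $D\geq0$ and $D(x,T(x))=0$ for all $x$. The pair $(u,u^*)$ is therefore conjugate, and it descends to $X$. In particular, Theorem \ref{thm:cont} applies to $v=\nabla u$.

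\subsection{A bound on the second derivatives}

Let $u$ be a smooth admissible solution. We bound $\nabla^2u$ by a Pogorelov-type computation, as in \cite{mtw,tw}. In this subsection, $C$ and $O(\cdot)$ depend only on $X$ and on the $C^2$ norms of $\log f$ and $\log g$. By Theorem \ref{thm:cont}, the functions $\Theta$ and $\Psi$ and their derivatives up to order two are $O(1)$ along the solution.

Since $\Theta\leq\Id$, the function $S=\Delta u+n+1$ satisfies
\[
\tr W+1\leq S\leq\tr W+C,\qquad|\nabla^2u|\leq CS.
\]
Let $x_0\in G$ be a maximum point of the $\Gamma$-invariant function $\log S+\frac\beta2|\nabla u|^2$, where $\beta\geq1$ is chosen below. We pick a left-invariant orthonormal frame $E_a$ in which $W(x_0)$ is diagonal, with eigenvalues $\lambda_a$. Let $Y_k$ be the right-invariant fields equal to $E_k$ at $x_0$.

The $Y_k$ commute with the $E_a$, and $\Delta=\sum_kY_k^2$ and $|\nabla u|^2=\sum_k(Y_ku)^2$. For a function $\phi$, we write $\phi_a=E_a\phi$. The components of its Hessian are $\phi_{ab}=\frac12(E_aE_b+E_bE_a)\phi$. With $(W^{ab})=W^{-1}$ and summation over repeated indices, the linearization of Eq.~\eqref{eq:MA} is
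\[
L\phi=W^{ab}\big(\phi_{ab}+\partial_c\Theta_{ab}\,\phi_c\big)-\Psi_{v_c}\phi_c .
\]

\paragraph{The gradient term}
Applying $Y_k$ to Eq.~\eqref{eq:MA} gives $L(Y_ku)=O(1)$. At $x_0$, we have
\[
(Y_ku)_a=E_kE_au=u_{ka}+\tfrac12\scal{[E_k,E_a]}v=W_{ak}-P_{ak},
\]
where $P=\Theta(v)+\frac12\ad_v$. By Eq.~\eqref{eq:theta},
\[
PP^\top=\Theta(v)^2+\tfrac14\theta(v)^2=\Big(\frac{\theta(v)/2}{\sin(\theta(v)/2)}\Big)^2\geq\Id .
\]
It follows that, at $x_0$,
\begin{equation}\label{eq:grad}
\tfrac12L|\nabla u|^2=\tr\big(W^{-1}(W-P)(W-P)^\top\big)+O(1)\geq\tr W+\tr W^{-1}-C.
\end{equation}

\paragraph{The Laplacian term}
Applying $Y_k$ twice to Eq.~\eqref{eq:MA} gives, for each $k$,
\[
L(Y_k^2u)=W^{ac}W^{bd}(Y_kW_{ab})(Y_kW_{cd})-W^{ab}\,\partial^2\Theta_{ab}(Y_kv,Y_kv)+O(1+|Y_kv|^2).
\]
The second term is nonnegative by Theorem \ref{thm:concave}, and $|Y_kv|\leq CS$. From here on, all sums are written explicitly and all quantities are evaluated at $x_0$. With $W_{abk}=E_kW_{ab}$, we get
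\begin{equation}\label{eq:lap}
LS\geq\sum_{a,b,k}\frac{W_{abk}^2}{\lambda_a\lambda_b}-CS^2\geq\sum_a\sigma_a-CS^2,\qquad
\sigma_a=\sum_k(2-\delta_{ak})\frac{W_{akk}^2}{\lambda_a\lambda_k}.
\end{equation}
In the second inequality, we have kept only the terms with $k=a$ or $k=b$.

\paragraph{The third derivatives}
Let $\tau_a=\sum_kW_{akk}$. Commuting the fields $E_a$, or differentiating $\Theta(v)$, produces only second derivatives of $u$. Hence $|S_a-\tau_a|\leq CS$. The Cauchy--Schwarz inequality gives
\[
\tau_a^2\leq\lambda_a\sigma_a\sum_k\frac{\lambda_k}{2-\delta_{ak}}\leq\lambda_a\sigma_a\,\frac{S+\lambda_a}2 .
\]
We distinguish two cases.
\begin{itemize}
\item If $\lambda_a\leq S/2$, then $S_a^2\leq\frac43\tau_a^2+4(S_a-\tau_a)^2\leq\lambda_a\sigma_aS+CS^2$.
\item If $\lambda_a>S/2$, we use that $x_0$ is a critical point, which gives $|S_a|\leq C\beta S^2$. Then $S_a^2\leq\tau_a^2+2|S_a||S_a-\tau_a|\leq\lambda_a\sigma_aS+C\beta S^3$.
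\end{itemize}
In both cases,
\begin{equation}\label{eq:third}
\frac{S_a^2}{\lambda_aS^2}\leq\frac{\sigma_a}S+\frac C{\lambda_a}+C\beta .
\end{equation}

\paragraph{The maximum principle}
Combining Eqs.~\eqref{eq:grad}, \eqref{eq:lap} and \eqref{eq:third}, we find
\[
0\geq\frac{LS}S-\sum_a\frac{S_a^2}{\lambda_aS^2}+\frac\beta2L|\nabla u|^2\geq(\beta-C)\big(\tr W+\tr W^{-1}\big)-C\beta ,
\]
with $C$ independent of $\beta$. The choice $\beta=C+1$ bounds $S(x_0)$. Since $|\nabla u|\leq\diam X$, it bounds $S$ everywhere. Finally, Eq.~\eqref{eq:MA} bounds $\det W$ from below.

\begin{theorem}[Second derivative estimate]\label{thm:C2}
A smooth admissible solution of Eq.~\eqref{eq:MA} satisfies $C^{-1}\Id\leq W\leq C\,\Id$, where $C$ depends only on $X$ and on the $C^2$ norms of $\log f$ and $\log g$.
\end{theorem}

\subsection{The method of continuity}

We conclude in the usual way, as in \cite{dg,lv}. Let $f_t=(1-t)g+tf$. Let $J$ be the set of $t\in[0,1]$ for which Eq.~\eqref{eq:MA}, with $f_t$ in place of $f$, has a smooth admissible solution. Taking $u=0$ shows that $0\in J$.

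The set $J$ is open. Fix $0<\alpha<1$, and consider the map $u\mapsto(g\circ T)\,j(v)\det W$. It sends the open set of admissible functions in $C^{2,\alpha}(X)/\R$ to the functions of $C^{\alpha}(X)$ with integral one. At a solution, its differential is $f_tL$. This operator is elliptic, has index zero on $C^{2,\alpha}(X)$, and has no term of order zero. Its kernel thus consists of the constants, and its range is exactly the space of functions with integral zero. The implicit function theorem applies, and the new solutions are smooth by Schauder theory.

The set $J$ is closed. By Theorem \ref{thm:C2}, the solutions normalized by $\int u=0$ are bounded in $C^2$ and the equation is uniformly elliptic along them, uniformly in $t$. The equation is concave in $\nabla^2u$. The Evans--Krylov estimate \cite[Thm.~17.14]{gt} and the Schauder estimates therefore give uniform bounds in every $C^k$. A limit of solutions is a smooth potential with $W>0$. Its gradient lies in $\Inj$ by (F1) and (F2), so it is an admissible solution. Hence $1\in J$.

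\begin{theorem}[Smoothness on $G/\Gamma$]\label{thm:smooth}
For smooth positive probability densities on $X=G/\Gamma$, the potential is smooth and the optimal map is a smooth diffeomorphism.
\end{theorem}

\section{Quotients and locally symmetric spaces}\label{sec:quot}

\subsection{Quotients by compact groups}

We now pass to quotients by lifting the densities, in the spirit of \cite{dg,km2}. Let $\M'$ be a compact manifold with the two following properties:
\begin{itemize}
\item for densities bounded away from zero and infinity, $\{D=0\}$ is the graph of a homeomorphism;
\item for smooth positive densities, the potential is smooth and the optimal map is a diffeomorphism.
\end{itemize}
Let $K$ be a compact Lie group acting freely and isometrically on $\M'$, with quotient map $\pi:\M'\to\M$. We show that $\M$ has the same two properties.

The volume $V$ of the fibers is a smooth positive function on $\M$. Given densities $f,g$ on $\M$, the functions $(f/V)\circ\pi$ and $(g/V)\circ\pi$ are $K$-invariant probability densities on $\M'$ that project to $f$ and $g$. Their potential is unique up to a constant, so it is $K$-invariant, and so is its conjugate.

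Since $c_\M(\pi x,\pi y)=\min_{k\in K}c_{\M'}(x,ky)$, this pair descends to a conjugate pair on $\M$, with gap
\[
D_\M(\pi x,\pi y)=\min_{k\in K}D_{\M'}(x,ky).
\]
The zero set of $D_{\M'}$ is the graph of a $K$-equivariant homeomorphism $T'$. The zero set of $D_\M$ is thus the graph of the homeomorphism $T$ induced by $T'$. This map pushes $f$ to $g$, so it is the optimal map. If the densities are smooth, then the potential, $T$ and $T^{-1}$ are smooth because $\pi$ is a submersion, and $T(x)\notin\Cut(x)$ by (F2).

The convexity statements descend as well, as in \cite{km2}. A manifold $\M$ of bi-invariant type is the base of a Riemannian submersion $\pi:G\to\M$. We identify $T_b\M$ with the horizontal space at a point $y\in\pi^{-1}(b)$. Let $F_z(p)=c(\exp_yp,y)-c(\exp_yp,z)$, which is convex on $\Seg(y)$ by Theorem \ref{thm:convex}.

A horizontal vector $p$ belongs to $\Seg(b)$ exactly when $p\in\Seg(y)$ and $F_z(p)\leq0$ for all $z\in\pi^{-1}(b)$. So $\Seg(b)$ is convex. On this set,
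\[
c_\M(\exp_bp,b)-c_\M(\exp_bp,b')=\max_{z\in\pi^{-1}(b')}F_z(p)
\]
is convex in $p$. For $p\in\Inj(b)$ and $b'$ near $b$, its second derivative in $p$ along $\eta$ is thus nonnegative, and it vanishes for $b'=b$. Differentiating twice along $b'=\exp_b(t\xi)$ gives $\mathfrak S_p(\xi,\eta)\geq0$.

Starting from Theorems \ref{thm:cont} and \ref{thm:smooth}, we have proved the following result.

\begin{theorem}[Optimal transport on manifolds of bi-invariant type]\label{thm:main}
Let $\M$ be of bi-invariant type, for instance a compact Lie group with a bi-invariant metric, a compact symmetric space, a compact normal homogeneous space, or a biquotient with the induced metric.
\begin{enumerate}
\item The injectivity domains of $\M$ are convex and its cross-curvature is nonnegative. In particular, $\M$ satisfies the weak MTW condition.
\item The optimal map between two probability densities bounded away from zero and infinity is a homeomorphism of $\M$.
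\item The optimal map $T$ between two smooth positive probability densities is a smooth diffeomorphism of $\M$, and $T(x)\notin\Cut(x)$ for every $x$.
\end{enumerate}
\end{theorem}

\subsection{Locally symmetric spaces}

It remains to check that a compact locally symmetric space $\M$ of nonnegative curvature is of bi-invariant type. Its universal cover is $\R^m\times\Sigma$, where $\Sigma$ is a simply connected symmetric space of compact type. Let $G_0$ be the universal cover of the identity component of $\Isom(\Sigma)$, which is compact and semisimple. Then $\Sigma=G_0/K$. Scaling the Killing form on each irreducible factor gives a bi-invariant metric for which $G_0\to\Sigma$ is a Riemannian submersion \cite{helgason}.

The deck group $\pi_1(\M)$ lies in $\Isom(\R^m)\times\Isom(\Sigma)$. Since $\Sigma$ is compact, its projection to $\Isom(\R^m)$ has a finite kernel and a discrete cocompact image. By Bieberbach's theorem, a subgroup of finite index is an extension of a lattice of translations by a finite group. Such a group is finitely generated with a finite commutator subgroup, so its center has finite index. Hence $\pi_1(\M)$ contains a subgroup $\Gamma\cong\Z^m$ of finite index that acts on $\R^m$ as a lattice of translations.

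The closure of the image of $\Gamma$ in $\Isom(\Sigma)$ is compact and abelian. Passing to a smaller subgroup of finite index, we may assume that this image lies in a torus and that $\Gamma$ is normal in $\pi_1(\M)$. This torus is the image of a torus of $G_0$. Lifting a basis of $\Gamma$, we obtain a homomorphism $\rho:\Gamma\to G_0$ that induces the action of $\Gamma$ on $\Sigma$.

Let $\Gamma$ act on $G=\R^m\times G_0$ by $(t,x)\mapsto(t+\gamma,\rho(\gamma)x)$, and let $X=G/\Gamma$. The group $K$ acts freely and isometrically on $X$ by right multiplication, and $X/K=(\R^m\times\Sigma)/\Gamma$. The manifold $\M$ is the quotient of $X/K$ by the finite group $\pi_1(\M)/\Gamma$, so it is of bi-invariant type. Theorem \ref{thm:main} and Loeper's obstruction \cite{loeper1} now give a complete answer for locally symmetric spaces.

\begin{theorem}[Optimal transport on locally symmetric spaces]\label{thm:locsym}
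For a compact locally symmetric space, the following properties are equivalent.
\begin{enumerate}
\item The sectional curvature is nonnegative.
\item The optimal map between any two smooth positive probability densities is continuous.
\item The optimal map between any two smooth positive probability densities is a smooth diffeomorphism.
\end{enumerate}
\end{theorem}

\section{Discussion}

The regularity of optimal transport on compact groups rests on one property of the Hessian of the squared distance: it is a sum of resolvents of an operator that is linear in the log. On a symmetric space, this Hessian is usually written as a function of the Jacobi operator $R(\cdot,w)w$, which is quadratic in $w$ and hides the concavity. On the group, the Jacobi operator is the square of $\frac12\theta(w)$. The cross-curvature then becomes the sum of squares of Eq.~\eqref{eq:sos}, and no computation with root systems is needed.

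For locally symmetric spaces, the neighboring log contains no covariant derivative of the curvature, and Theorem \ref{thm:locsym} shows that the sign of its cubic term decides the regularity of the transport. This is false for general manifolds \cite{kim}, and we do not characterize all the manifolds on which optimal transport is smooth. Some quantitative questions also remain. The constant $M_0$ of Theorem \ref{thm:harnack} is explicit, but the distance $\delta$ to the conjugate locus is obtained by compactness. We have not derived a H\"older exponent for bounded densities, nor $C^{2,\alpha}$ estimates for densities that are only H\"older continuous.

\end{document}
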